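\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{enumitem}
\usepackage[margin=1.05in]{geometry}
\usepackage[hidelinks]{hyperref}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\GL}{\operatorname{GL}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=*}

\title[Rectifiability of Abhyankar's space lines]{On the rectifiability of
Abhyankar's space lines and of lines with rotational symmetry}
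\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Abhyankar conjectured in 1977 that the embedded lines
$t\mapsto(t^n,t^{n+1},t+t^{n+2})$, $n\geq3$, cannot be straightened by
polynomial automorphisms of affine three-space. Craighero straightened
them for $n=3$ and $n=4$; in characteristic zero all cases $n\geq5$ have
remained open. We prove that every one of these lines is rectifiable, and
we construct a rectifier and its inverse over $\mathbb Z[1/(n+1)]$. The
construction passes through an auxiliary plane projection. An identity
for Dickson polynomials shows that its double points satisfy a binomial
equation, which allows two automorphisms of Nagata type to be joined.
The same method rectifies every complex line which is invariant under a
rotation of order $N\geq3$ and has degree $N$ over the axis, and every
embedded line $(t^3,t^m,h(t))$ in characteristic zero. We do not decide
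whether an arbitrary complex line is rectifiable. Positive characteristic
is treated in an appendix.
\end{abstract}
\maketitle
\tableofcontents
\setcounter{section}{-1}
\section{Introduction}\label{sec:introduction}

This paper concerns the first curves proposed as counterexamples to the
rectifiability of lines in affine three-space. A closed embedding
$i:\A^1\hookrightarrow\A^3$ is \emph{rectifiable} if some polynomial
automorphism $\Phi$, called a \emph{rectifier}, satisfies
\[
 \Phi(i(t))=(t,0,0).
\]
Over $\C$, every line in the plane can be straightened in this way
\cite{AM,Suzuki}, and so can every line in $\A^r$ with $r\geq4$; see
\cite{Srinivas}. Abhyankar \cite{Abhyankar} expected dimension three to be
different. He conjectured in particular that the embeddings
\begin{equation}\label{eq:gamma}
 \gamma_n(t)=\bigl(t^n,\ t^{n+1},\ t+t^{n+2}\bigr),\qquad n\geq3,
\end{equation}
are not rectifiable. Craighero rectified $\gamma_3$ and $\gamma_4$
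\cite{Craighero85,Craighero88}, and Bhatwadekar and Roy rectified all
$\gamma_n$ in positive characteristic \cite{BR}. In characteristic zero,
the cases $n\geq5$ are recorded as open by Lewis \cite{Lewis} and, most
recently, by Frolov and Dorofeev \cite[Section~0.1]{FD}.

Our first result shows that the conjecture fails for every $n$.

\begin{samepage}
\begin{theorem}\label{thm:intro-abhyankar}
For every $n\geq3$, the embedding $\gamma_n$ has a rectifier which,
together with its inverse, is defined over $\Z[1/(n+1)]$. Moreover,
$\gamma_n$ is rectifiable over every field.
\end{theorem}
\end{samepage}

The proof keeps the middle component of $\gamma_n$ fixed. Put $N=n+1$,
$x=t^N$ and $s=t^{N-1}$. The other two components are $s$ and $(1+x)t$,
and the difficulty is to remove the factor $1+x$. We do so by way of an
intermediate coordinate whose restriction to the curve is
\[
 v=\alpha(x)t+\beta(x)s.
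\]
It is proportional to $s$ over the roots of $\alpha$, and to $t$ over the
roots of $\beta$. For this reason, in passing from $s$ to $v$ we may divide
the remaining component by any power of $\alpha$, and in passing from $v$
to $t$ we may clear any power of $\beta$ from its denominator.

Two facts connect these steps. First, since $ts=x$, the double points of
the plane curve $(x,v)$ satisfy the binomial equation
\begin{equation}\label{eq:intro-binomial}
 \alpha^N=\beta^Nx^{N-2}.
\end{equation}
It converts a denominator $\alpha^N$ into one which the second step can
clear. Second, the factor $1+x$ matters only modulo $x^{N-2}$, and there
its inverse has an $N$th root. We take this root for $\alpha$.

The same two facts give a general criterion, with no bound on the degrees
of the components.

\begin{samepage}
\begin{theorem}\label{thm:intro-criterion}
Let $k$ be an algebraically closed field of characteristic zero, let
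$N\geq3$, and let $a_1,a_2,b_1,b_2\in k[x]$. Suppose that
\[
 t\longmapsto\bigl(t^N,\ a_1(t^N)t+b_1(t^N)t^{N-1},\
                        a_2(t^N)t+b_2(t^N)t^{N-1}\bigr)
\]
is a closed embedding. If each root of $a_1b_2-a_2b_1$ is a common root of
$a_1,a_2$ or a common root of $b_1,b_2$, then this embedding is rectifiable.
\end{theorem}
\end{samepage}

After its first two components are interchanged, $\gamma_n$ is invariant
under a rotation of order $n+1$ about the first axis. This symmetry and
the degree over the axis already force rectifiability.

\begin{corollary}\label{cor:intro-rotation}
Let $\zeta$ be a primitive $N$th root of unity, $N\geq3$. Suppose that an
embedded line $C\subset\A^3_{\C}$ is invariant under
$(x,y,z)\mapsto(x,\zeta y,\zeta^{-1}z)$ and that $x$ has degree $N$ on $C$.
Then $C$ is rectifiable.
\end{corollary}

\begin{proof}
A nontrivial power of the rotation fixes only the $x$-axis, and $C$ is not
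this axis. Thus the induced automorphism of $C$ has order $N$. In a
suitable parameter it is $t\mapsto\eta t$, with $\eta$ of order $N$. The
function $x$ is invariant of degree $N$, so an affine change of this
coordinate gives $x=t^N$. Since $C$ is immersed at $t=0$, one of $y,z$ has
a nonzero linear term, whence $\eta=\zeta^{\pm1}$. After interchanging $y$
and $z$ if necessary, we have $y=a(t^N)t$ and $z=b(t^N)t^{N-1}$.
Apply Theorem~\ref{thm:intro-criterion} with $a_2=b_1=0$.
\end{proof}

Abhyankar also proposed the wider family $(t^n,t^m,t+t^l)$ as a source of
nonrectifiable lines; see \cite[Section~1]{Shastri}. When two components
are monomials, our construction needs no extension of the ground field.

\begin{samepage}
\begin{theorem}\label{thm:intro-monomial}
Let $k$ be a field of characteristic zero, let $N\geq3$, and let $m\geq2$
satisfy $m\equiv\pm1\pmod N$. Let $h_0,h_1,h_2\in k[x]$ with
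$h_1(0)\ne0$, and suppose that $N=3$ or $h_2(0)=0$. Then
\[
 t\longmapsto\bigl(t^N,\ t^m,\ h_0(t^N)+h_1(t^N)t+h_2(t^N)t^{N-1}\bigr)
\]
is a closed embedding which is rectifiable over $k$. Furthermore, every
closed embedding of the form $(t^3,t^m,h(t))$, with $m\geq1$ and
$h\in k[t]$ arbitrary, is rectifiable over $k$.
\end{theorem}
\end{samepage}

\subsection{Further examples}

Frolov and Dorofeev rectify the Shastri trefoil over $\C$, and list three
explicit cases which they could not rectify \cite[(0.1)--(0.3)]{FD}. One is
the family $\gamma_n$, $n\geq5$. Another is
\begin{equation}\label{eq:intro-cubic}
 t\longmapsto(t^3,\ t^5,\ t+t^2+2t^4),
\end{equation}
which falls under Theorem~\ref{thm:intro-monomial}; see
Example~\ref{ex:cubic}. The remaining one has first component $t^3-3t$.
Our method requires a monomial component and does not settle that case.

\subsection{Comparison with earlier rectifications}

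A survey of the known cases of $(t^n,t^m,t+t^l)$, $l>n$, with unified
proofs, is given in \cite{Lewis}. In characteristic zero, Bhatwadekar and
Roy treat $m\equiv1\pmod n$ when $l\equiv-1\pmod n$ or $n=4$. Lewis extends
the case $l\equiv-1$ to other residues of $m$ under a lower bound on $l$,
and extends a family of Kuroda defined by an inequality between the
exponents \cite[Theorems~8 and~12]{Lewis}. Thus, for a binomial third
component, the cases $l\equiv-1\pmod N$, $l>N$, of
Theorem~\ref{thm:intro-monomial} were known. The curves $\gamma_n$ belong
to the case $m\equiv-1$, $l\equiv1\pmod N$.

Several ingredients of our proof come from earlier work. The automorphisms
of Lemma~\ref{lem:finite-inverse} go back to Russell \cite{Russell}; see
also \cite{EEM} and \cite[Lemma~9.4]{FD}. Our final step, from $v$ to $t$,
is the mechanism of \cite[Theorem~9.7]{FD}. The power-sum identity behind
\eqref{eq:intro-binomial} is used for $v=t+t^{bn-1}$ in
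\cite[Lemma~10]{Lewis}. Replacing an entry by a power modulo the other
entries is a familiar device for unimodular rows \cite{Suslin}. What is
added here is the intermediate coordinate $v$ with a nonconstant
coefficient $\alpha$, obtained by extracting a root, and the use of
\eqref{eq:intro-binomial} to move a denominator from the roots of $\alpha$
to those of $\beta$.

\subsection{Further questions}

Remark~\ref{rem:double-points} explains why the argument is confined to
exponents congruent to $0$ or $\pm1$ modulo $N$.

\begin{question}
Is every closed embedding $(t^n,t^m,h(t))$ rectifiable over $\C$?
\end{question}

\begin{question}
Does Corollary~\ref{cor:intro-rotation} hold for the symmetries
$(x,y,z)\mapsto(x,\zeta y,\zeta^mz)$ with arbitrary $m$? A small case which
our theorems do not cover is $(t^5,\ t+t^6,\ t^7)$.
\end{question}

\subsection{Organization of the paper}

The first part sets up the method over an arbitrary integral domain.
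Section~\ref{sec:reminders} fixes the notation, Section~\ref{sec:exchange}
describes the basic move, and Section~\ref{sec:dickson} joins two such
moves. The second part proves the three theorems above in characteristic
zero and gives formulas for the rectifier of $\gamma_n$. The appendix
completes Theorem~\ref{thm:intro-abhyankar} in positive characteristic.
No proof depends on a computer calculation.

\part{Exchanges of generators}
\section{Definitions and reminders on pairs of generators}
\label{sec:reminders}

We fix the first component of a curve and regard the other two as a pair
of elements of a finite algebra. In this part $k$ is an integral domain,
$N\geq2$, and
\[
 R=k[x]\subset B=k[t],\qquad x=t^N.
\]
The $R$-module $B$ is free with basis $1,t,\ldots,t^{N-1}$.

\subsection{Equivalence of pairs}

The map $t\mapsto(t^N,v,w)$ is a closed embedding exactly when
$R[v,w]=B$. In that case we call $(v,w)$ a \emph{generating pair}.

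\begin{definition}
Two pairs in $B^2$ are \emph{equivalent}, written $(v,w)\sim(v',w')$, if
$v'=F(v,w)$ and $w'=J(v,w)$ for an automorphism $(F,J)$ of the $R$-algebra
$R[Y,Z]$. A pair is \emph{trivial} if it is equivalent to $(t,\omega)$ for
some $\omega\in B$.
\end{definition}

Equivalent pairs generate the same $R$-algebra. Applying a matrix in
$\GL_2(R)$, or adding an element of $R[v]$ to $w$, does not change the
class of $(v,w)$. The next observation is standard; compare
\cite[Lemma~1]{Lewis}.

\begin{lemma}\label{lem:graph}
If $(v,w)$ is trivial, then $t\mapsto(t^N,v,w)$ is a closed embedding which
is rectifiable over $k$.
\end{lemma}

\begin{proof}
Let $(F,J)$ carry $(v,w)$ to $(t,\omega)$. Then $(x,F,J)$ is an automorphism
of $\A^3_k$ taking the curve to $(t^N,t,\omega(t))$. Compose it with the
automorphism $(x,T,W)\mapsto(T,\ x-T^N,\ W-\omega(T))$.
\end{proof}

\subsection{The height module}

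For fixed $v$, the class of $(v,w)$ depends only on the image of $w$ in
the following module.

\begin{definition}
The \emph{height module} of $v\in B$ is the finitely generated $R$-module
\[
 Q(v)=B/R[v].
\]
For $\pi\in R$, we say that $v$ is \emph{primitive modulo $\pi$} if it
generates the $R$-algebra $B/\pi B$.
\end{definition}

\begin{lemma}\label{lem:cancel}
If $v$ is primitive modulo $\pi$ and $\kappa$ divides a power of $\pi$,
then $(1-\lambda\kappa)Q(v)=0$ for some $\lambda\in R$. In particular,
multiplication by $\kappa$ is bijective on $Q(v)$.
\end{lemma}

\begin{proof}
Primitivity says that $\pi Q(v)=Q(v)$. Hence $\kappa Q(v)=Q(v)$, and
Nakayama's lemma gives $\lambda$.
\end{proof}

\subsection{Roots modulo a polynomial}

We need two elementary forms of Hensel's lemma.

\begin{lemma}\label{lem:roots}
Let $e$ be a positive integer which is invertible in $k$, and let $a\in R$.
\begin{enumerate}
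\item If $a(0)=1$, then for each $r\geq1$ there is $\alpha\in R$ with
$\alpha(0)=1$ and $\alpha^ea\equiv1\pmod{x^r}$.
\item If $k$ is an algebraically closed field and $a$ is coprime to a
nonzero $f\in R$, then there is $\alpha\in R$ with
$\alpha^ea\equiv1\pmod f$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), start with $\alpha=1$. If
$\alpha^ea\equiv1+cx^j\pmod{x^{j+1}}$ with $j\geq1$, replace $\alpha$ by
$\alpha-(c/e)x^j$. For (ii), at each root $\xi$ of $f$ choose an $e$th root
of $a(\xi)^{-1}$, and lift it modulo the required power of $x-\xi$ by
applying (i) to $a/a(\xi)$. The Chinese remainder theorem combines the
lifts.
\end{proof}

\section{Finite inverses and the exchange of a generator}
\label{sec:exchange}

If $v'=w$ in $Q(v)$, then plainly $(v,w)\sim(v',-v)$. We show that this
exchange remains possible when $v'=\kappa w$ in $Q(v)$, provided that $v$
is primitive and proportional to $v'$ over the zeros of $\kappa$. We begin
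with the known automorphisms which realize it; the proof is included for
completeness and follows \cite[Lemma~9.4 and Proposition~9.5]{FD}.

\begin{lemma}\label{lem:finite-inverse}
Let $\kappa,\pi\in R$ be nonzero, with $\kappa$ dividing a power of $\pi$.
Let $u\in R$ be invertible modulo $\pi$, and let $P\in R[Y]$ satisfy
$P\equiv uY$ modulo the ideal $(\pi,\kappa)$. Then there is $G\in R[T]$ with
\[
 P(G(T))\equiv T,\qquad G(P(Y))\equiv Y\pmod\kappa.
\]
The formulas
\begin{equation}\label{eq:automorphism}
 F=P(Y)+\kappa Z,\qquad J=\frac{G(F)-Y}{\kappa}
\end{equation}
define an automorphism of $R[Y,Z]$ over $R$, with inverse
\begin{equation}\label{eq:automorphism-inverse}
 Y=G(F)-\kappa J,\qquad Z=\frac{F-P(G(F)-\kappa J)}{\kappa}.
\end{equation}
\end{lemma}

\begin{proof}
In $S=R/(\kappa)$ the element $\pi$ is nilpotent, and so $u$ is a unit.
Write $P=uY+\pi P_1(Y)$ in $S[Y]$ and define
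\begin{equation}\label{eq:iteration}
 G_0=u^{-1}T,\qquad G_{j+1}=u^{-1}\bigl(T-\pi P_1(G_j)\bigr).
\end{equation}
By induction $G_{j+1}-G_j\in\pi^{j+1}S[T]$. The sequence is therefore
eventually constant, and its final value $G$ satisfies $P(G)=T$. For
$Y'\in S[Y]$ we have $P(Y)-P(Y')=(Y-Y')U$, where $U$ is $u$ plus a
nilpotent, hence a unit. Taking $Y'=G(P(Y))$ gives $G(P(Y))=Y$.

Lift $G$ to $R[T]$. The two congruences show that the numerators in
\eqref{eq:automorphism} and \eqref{eq:automorphism-inverse} are divisible
by $\kappa$, the latter when $F,J$ are regarded as independent variables.
Both maps are thus polynomial. They are inverse to each other over
$R[1/\kappa]$, and hence over the domain $R$.
\end{proof}

\begin{proposition}\label{prop:exchange}
Let $v,w,v'\in B$, and let $\kappa,\pi\in R$ be nonzero, with $\kappa$
dividing a power of $\pi$. Assume that
\begin{enumerate}
\item $v$ is primitive modulo $\pi$;
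\item $v'\equiv uv\pmod{\pi B}$ for some $u\in R$ invertible modulo $\pi$;
\item $v'=\kappa w$ in $Q(v)$.
\end{enumerate}
Then $(v,w)\sim(v',w')$ for an element $w'\in B$ such that
\[
 \kappa w'=-v\quad\text{in }Q(v').
\]
\end{proposition}

\begin{proof}
By (iii), $v'=P(v)+\kappa w$ for some $P\in R[Y]$. Reducing modulo the
characteristic polynomial of multiplication by $v$, we may assume that
$\deg P<N$. Put $\mathfrak a=(\pi,\kappa)$. By (i) and the Cayley--Hamilton
theorem, $1,v,\ldots,v^{N-1}$ generate $B/\mathfrak aB$ over
$R/\mathfrak a$. This module is free of rank $N$, so these elements form a
basis. By (ii), $P(v)\equiv uv\pmod{\mathfrak aB}$, and comparison of
coefficients gives $P\equiv uY\pmod{\mathfrak a}$.

Let $(F,J)$ be the automorphism of Lemma~\ref{lem:finite-inverse}. Then
$F(v,w)=v'$, and $w'=J(v,w)$ satisfies $\kappa w'=G(v')-v$.
\end{proof}

\section{The Dickson relation}\label{sec:dickson}

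An exchange leaves a denominator $\kappa$ in the height module of the new
generator. We now choose that generator so that the denominator can be
rewritten. From here until the appendix we assume $N\geq3$ and put
$s=t^{N-1}$. Then
\begin{equation}\label{eq:ts}
 ts=x,\qquad s^{N-1}=x^{N-2}t.
\end{equation}

\subsection{A binomial annihilator}

The Dickson polynomial $D_j\in\Z[V,p]$ is defined by
$D_j(X_1+X_2,X_1X_2)=X_1^j+X_2^j$. For $j\geq1$ it is monic of degree $j$
in $V$.

\begin{lemma}\label{lem:dickson}
Let $\alpha,\beta\in R$ and $v=\alpha t+\beta s$.
\begin{enumerate}
\item The polynomial $d=\alpha^N-\beta^Nx^{N-2}$ annihilates the images of
$t$ and $s$ in $Q(v)$.
\item If $(\alpha,\beta x)=R$, then $v$ is primitive modulo each of
$\alpha$, $\beta$ and $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
The elements $\alpha t$ and $\beta s$ have sum $v$ and product
$\alpha\beta x\in R$. By \eqref{eq:ts}, the ring $R[v]$ therefore contains
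\begin{equation}\label{eq:vstar}
 v^*=D_{N-1}(v,\alpha\beta x)=\beta^{N-1}x^{N-2}t+\alpha^{N-1}s.
\end{equation}
Assertion (i) follows from
\[
 dt=\alpha^{N-1}v-\beta v^*,\qquad ds=\alpha v^*-\beta^{N-1}x^{N-2}v.
\]

For (ii), modulo $\alpha$ we have $v\equiv\beta s$ with $\beta$ and $x$
invertible, and \eqref{eq:ts} recovers $t$. Modulo $\beta$ we have
$v\equiv\alpha t$ with $\alpha$ invertible. Finally $B/xB=k[t]/(t^N)$, and
$\alpha(0)$ is a unit. Since $N\geq3$, the $j$th power of $v$ is
$\alpha(0)^jt^j$ plus terms of higher order. Thus $1,v,\ldots,v^{N-1}$ is a
basis of $B/xB$.
\end{proof}

\begin{remark}\label{rem:double-points}
Over $\C$, the first assertion has a simple meaning. If
$t_1^N=t_2^N=x\ne0$, then
\[
 v(t_1)-v(t_2)=(t_1-t_2)\Bigl(\alpha-\frac{\beta x}{t_1t_2}\Bigr),
 \qquad (t_1t_2)^N=x^2.
\]
Hence $d$ vanishes at the double points of the plane curve $(x,v)$. For
$\alpha t+\beta t^m$ in place of $v$, a double point with $t_2=\zeta t_1$
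would instead satisfy
\[
 (-\alpha)^N=\Bigl(\frac{1-\zeta^m}{1-\zeta}\Bigr)^N\beta^Nx^{m-1}.
\]
For general $m$ the constant depends on $\zeta$, and these equations do not
reduce to a single binomial.
\end{remark}

\subsection{Two successive exchanges}

All our results in characteristic zero are deduced from the following
statement.

\begin{samepage}
\begin{proposition}\label{prop:two-exchanges}
Let $a,b,c\in R$. Suppose that an integer $l\geq1$ and nonzero elements
$\alpha,\beta,\kappa\in R$ satisfy the following conditions:
\begin{enumerate}
\item $(\alpha,\beta x)=R$;
\item $\alpha^{Nl}a\equiv1\pmod{b^{N-1}x^{N-2}}$;
\item $\beta\equiv\alpha^{Nl+1}c\pmod b$;
\item $b\kappa=\beta^{Nl+1}x^{(N-2)l}$, and $\kappa$ divides a power of
$\beta$.
\end{enumerate}
Then the pair $(bs,\ at+cs)$ is trivial.
\end{proposition}
\end{samepage}

\begin{proof}
Put $y=bs$, $z=at+cs$ and $v=\alpha t+\beta s$. By (iv), $b$ divides a power
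of $\beta x$. Thus $b$, $\beta$ and $x$ are invertible modulo $\alpha$.

\emph{From $y$ to $v$.}
By \eqref{eq:ts}, $y^{N-1}=b^{N-1}x^{N-2}t$. In particular $y$ is primitive
modulo $\alpha$. Also $v\equiv\beta s$ is a unit multiple of $y$ modulo
$\alpha$. Conditions (ii) and (iii) give
\[
 \alpha^{Nl+1}z-v
 =\alpha(\alpha^{Nl}a-1)t+(\alpha^{Nl+1}c-\beta)s\in Ry^{N-1}+Ry.
\]
So $v=\alpha^{Nl+1}z$ in $Q(y)$. Proposition~\ref{prop:exchange}, with
$\pi=\alpha$ and multiplier $\alpha^{Nl+1}$, yields $(y,z)\sim(v,w)$, where
\begin{equation}\label{eq:first-height}
 \alpha^{Nl+1}w=-bs\quad\text{in }Q(v).
\end{equation}

\emph{Moving the denominator.}
We compute in $Q(v)$. By Lemmas~\ref{lem:dickson}(ii) and~\ref{lem:cancel},
the elements $\alpha,\beta,x$ act bijectively on this module, and hence so
does $b$. Lemma~\ref{lem:dickson}(i) and \eqref{eq:first-height} now give
$dw=0$. Consequently
\[
 \alpha^{Nl}w=\beta^{Nl}x^{(N-2)l}w.
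\]
Since $v$ is zero in $Q(v)$, we also have $-\beta s=\alpha t$. Using (iv),
we obtain
\[
 \alpha b\,\kappa w
 =\alpha\beta^{Nl+1}x^{(N-2)l}w
 =\beta\alpha^{Nl+1}w
 =-b\beta s
 =\alpha b\,t.
\]
Cancellation of $\alpha b$ leaves
\begin{equation}\label{eq:second-height}
 t=\kappa w\quad\text{in }Q(v).
\end{equation}

\emph{From $v$ to $t$.}
Modulo $\beta$, the element $v$ is primitive and $t\equiv\alpha^{-1}v$.
Moreover $\kappa$ divides a power of $\beta$. In view of
\eqref{eq:second-height}, Proposition~\ref{prop:exchange} applies with
$\pi=\beta$ and $v'=t$. It gives $(v,w)\sim(t,\omega)$ for some
$\omega\in B$.
\end{proof}

\part{Concrete rectifications}
\section{Rectification of Abhyankar's lines}\label{sec:abhyankar}

Put $N=n+1$ and $k=\Z[1/N]$. After interchanging the first two ambient
coordinates, we write the curve \eqref{eq:gamma} as
\begin{equation}\label{eq:gamma-reordered}
 (x,y,z)=\bigl(t^N,\ t^{N-1},\ t+t^{N+1}\bigr).
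\end{equation}
The corresponding pair is $(s,(1+x)t)$.

\begin{theorem}\label{thm:abhyankar}
The curve \eqref{eq:gamma-reordered} is rectifiable over $\Z[1/N]$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:roots}(i), there are $\alpha,\sigma\in R$ with
\begin{equation}\label{eq:alpha}
 \alpha(0)=1,\qquad \alpha^N(1+x)=1+x^{N-2}\sigma.
\end{equation}
The four conditions of Proposition~\ref{prop:two-exchanges} hold for
\[
 a=1+x,\quad b=1,\quad c=0,\qquad l=1,\quad\beta=x,\quad\kappa=x^{2N-1}.
\]
The pair is therefore trivial, and Lemma~\ref{lem:graph} applies.
\end{proof}

By base change, this proves Theorem~\ref{thm:intro-abhyankar} over every
field whose characteristic does not divide $n+1$. The other fields are
covered by Proposition~\ref{prop:finite-field}.

\subsection{The rectifier and its inverse}

We write out the automorphisms supplied by the proof. Here $x,y,z$ are the
ambient variables, and $\alpha,\sigma$ are as in \eqref{eq:alpha}. Put
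\[
 P(Y)=xY-\alpha\sigma Y^{N-1}.
\]
Since $x$ is invertible modulo $\alpha$, the iteration
\eqref{eq:iteration} computes an inverse $G$ of $P$ modulo $\alpha^{N+1}$.
The first automorphism is $(x,F,J)$, where
\begin{equation}\label{eq:first-automorphism}
 F=P(y)+\alpha^{N+1}z,\qquad J=\frac{G(F)-y}{\alpha^{N+1}}.
\end{equation}
On the curve, $\alpha^{N+1}z=\alpha t+\alpha\sigma y^{N-1}$. Thus $F$
restricts to $v=\alpha t+xs$, and $J$ restricts to an element $w$ with
$\alpha^{N+1}w=G(v)-s$.

Define two polynomials in $R[V]$ by
\begin{align*}
 \chi(V)&=D_N(V,\alpha x^2)-\alpha^Nx-x^{2N-1},\\
 E(V)&=(\alpha^N+x^{2N-2})V-\alpha xD_{N-1}(V,\alpha x^2)-x^{2N-1}G(V).
\end{align*}
Then $\chi$ is monic of degree $N$, and $\chi(v)=0$. By \eqref{eq:vstar},
\[
 E(v)=\alpha^{N+1}t+x^{2N-1}s-x^{2N-1}G(v)
     =\alpha^{N+1}\bigl(t-x^{2N-1}w\bigr).
\]
By \eqref{eq:second-height}, $t-x^{2N-1}w=\widetilde P(v)$ for a polynomial
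$\widetilde P\in R[V]$ of degree less than $N$. The elements
$1,v,\ldots,v^{N-1}$ are linearly independent over $R$, since they form a
basis modulo $x$. It follows that
\[
 \widetilde P=\frac{\text{the remainder of $E$ modulo $\chi$}}{\alpha^{N+1}},
\]
and that this division is exact. As $v\equiv t\pmod{xB}$, we have
$\widetilde P\equiv V\pmod x$. Let $\widetilde G$ be its inverse modulo
$x^{2N-1}$, and set
\[
 H=\widetilde P(F)+x^{2N-1}J,\qquad
 W=\frac{\widetilde G(H)-F}{x^{2N-1}}.
\]
The coordinate $H$ restricts to $t$. If $\omega(t)$ denotes the restriction
of $W$, the rectifier is
\[
 \Phi=\bigl(H,\ x-H^N,\ W-\omega(H)\bigr).
\]
Its inverse sends $(T,X,Z)$ to the point $(x,y,z)$ obtained successively
from
\begin{align*}
 x&=X+T^N, &
 F&=\widetilde G(T)-x^{2N-1}\bigl(Z+\omega(T)\bigr), &
 J&=\frac{T-\widetilde P(F)}{x^{2N-1}},\\
 y&=G(F)-\alpha^{N+1}J, &
 z&=\frac{F-P(y)}{\alpha^{N+1}}.
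\end{align*}
All quotients are polynomials over $\Z[1/N]$ by
Lemma~\ref{lem:finite-inverse}.

\subsection{The case \texorpdfstring{$n=5$}{n=5}}

For $(x,y,z)=(t^6,t^5,t+t^7)$, truncation of the series $(1+x)^{-1/6}$
gives
\[
 \alpha=1-\frac{x}{6}+\frac{7x^2}{72}-\frac{91x^3}{1296},\qquad
 \sigma=\frac{\alpha^6(1+x)-1}{x^4}.
\]
The intermediate coordinate is $F=xy-\alpha\sigma y^5+\alpha^7z$, and its
restriction to the curve is
\[
 v=t-\frac{t^7}{6}+t^{11}+\frac{7t^{13}}{72}-\frac{91t^{19}}{1296}.
\]
The Dickson relation \eqref{eq:vstar} reads
\[
 v^5-5\alpha x^2v^3+5\alpha^2x^4v=x^9t+\alpha^5t^5,
\]
and $d=\alpha^6-x^{10}$. In $Q(v)$ the companion of $v$ is therefore
\[
 w=-\alpha^{-7}t^5=x^{-1}\alpha^{-6}t=x^{-11}t.
\]
The second exchange clears $x^{11}$ and produces the coordinate $H$.

\section{Lines with two monomial components}\label{sec:monomial}

For these lines roots have to be extracted only modulo a power of $x$, and
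this can be done over the ground field.

\begin{proof}[Proof of Theorem~\ref{thm:intro-monomial}]
A shear and a scaling of the third coordinate reduce us to $h_0=0$ and
$h_1(0)=1$. By Lemma~\ref{lem:graph}, it suffices to prove that
$(t^m,\ h_1t+h_2s)$ is trivial.

\emph{The case $m\equiv-1$.}
Here $t^m=x^is$ with $i\geq0$. If $i=0$, subtract $h_2s$ from the second
entry, so that $h_2=0$. Put $l=\max(i,1)$. By Lemma~\ref{lem:roots}(i) and
the Chinese remainder theorem, choose nonzero $\alpha,\beta\in R$ with
$\alpha(0)=1$ and
\[
 \alpha^{Nl}h_1\equiv1\pmod{x^{i(N-1)+N-2}},\qquad
 \beta\equiv\alpha^{Nl+1}h_2\pmod{x^{i+1}},\qquad
 \beta\equiv1\pmod\alpha.
\]
Conditions (i)--(iii) of Proposition~\ref{prop:two-exchanges} hold for
$(a,b,c)=(h_1,x^i,h_2)$. The equality in (iv) holds with
\[
 \kappa=\beta^{Nl+1}x^{(N-2)l-i}.
\]
If $h_2(0)=0$, then $x$ divides $\beta$. Otherwise $N=3$ and $l=i\geq1$, so
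the exponent of $x$ is zero. In both cases $\kappa$ divides a power of
$\beta$.

\emph{The case $m\equiv1$.}
Here $t^m=x^it$ with $i\geq1$. Choose $p,q\in R$ with $px^i+qh_1=1$; in
particular $q\ne0$. The matrix with rows $(-h_1,x^i)$ and $(p,q)$ has
determinant $-1$ and carries our pair to
\[
 (x^ih_2s,\ t+qh_2s).
\]
If $h_2=0$, this pair is trivial. Otherwise apply
Proposition~\ref{prop:two-exchanges} to $(a,b,c)=(1,x^ih_2,qh_2)$ with
\[
 l=i,\qquad\alpha=1,\qquad\beta=qh_2,\qquad\kappa=q\beta^{Ni}x^{(N-3)i}.
\]
The element $\kappa$ divides a power of $\beta$, since $N=3$ or $x$ divides
$h_2$.

\emph{The last assertion.}
Let $(t^3,t^m,h)$ be a closed embedding. If $m=1$, it is a graph. If $3$
divides $m$, a shear moves it into a coordinate plane, where it is
rectifiable by the Abhyankar--Moh--Suzuki theorem \cite{AM,Suzuki}. In the
other cases $m\geq2$ and $m\equiv\pm1\pmod3$, and $h'(0)\ne0$ because the
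curve is immersed at $t=0$. Every such $h$ has the form required in the
first assertion.
\end{proof}

\begin{example}\label{ex:cubic}
For the curve \eqref{eq:intro-cubic} we have $N=3$ and
$(a,b,c)=(1+2x,x,1)$. Proposition~\ref{prop:two-exchanges} applies with
\[
 l=1,\qquad\alpha=1-\frac{2x}{3}+\frac{8x^2}{9},\qquad\beta=\kappa=1.
\]
Thus $v=\alpha t+t^2$ and $d=\alpha^3-x$. After the first exchange the
companion is $w=-\alpha^{-4}xt^2=-\alpha^{-1}t^2=t$ in $Q(v)$, and the
second exchange is an ordinary shear followed by a linear map.
\end{example}

\section{The general criterion}\label{sec:criterion}

In this section $k$ is an algebraically closed field of characteristic
zero. We use two properties of a generating pair
$(a_1t+b_1s,\ a_2t+b_2s)$. The four coefficients have no common root $\xi$,
since the pair generates the $N$-dimensional algebra $B/(x-\xi)B$. Also
$a_1$ and $a_2$ do not both vanish at $0$, since two multiples of $t^2$
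cannot generate $k[t]/(t^N)$.

\subsection{Triangular pairs}

Roots are now extracted at all zeros of $b$, and not only at the origin.

\begin{proposition}\label{prop:triangular}
Let $(bs,\ at+cs)$ be a generating pair with $b\ne0$. If every root of $b$
is a root of $c$, then the pair is trivial.
\end{proposition}

\begin{proof}
The two properties above show that $a$ is coprime to $bx$. Fix
$l\geq\max(1,\deg b)$. By Lemma~\ref{lem:roots}(ii), choose $\alpha$ with
\[
 \alpha^{Nl}a\equiv1\pmod{(bx)^{N-1}}.
\]
Then $\alpha$ is coprime to $bx$. Choose a nonzero $\beta\in R$ with
\[
 \beta\equiv\alpha^{Nl+1}c\pmod b,\qquad\beta(0)=0,\qquad
 \beta\equiv1\pmod\alpha.
\]
This is possible by the Chinese remainder theorem: if $b(0)=0$, the middle
condition follows from the first. Every root of $bx$ is a root of $\beta$.
Hence $b$ divides $\beta^l$, and $\kappa=\beta^{Nl+1}x^{(N-2)l}/b$ is a
polynomial dividing a power of $\beta$.
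Proposition~\ref{prop:two-exchanges} applies.
\end{proof}

\subsection{Reduction to the triangular case}

One further exchange brings the pairs of
Theorem~\ref{thm:intro-criterion} to this form.

\begin{proof}[Proof of Theorem~\ref{thm:intro-criterion}]
Put $\delta=a_1b_2-a_2b_1$. Suppose first that $\delta=0$. Then every
element of $k$ is a root of $\delta$, while $a_1,a_2$ have only finitely
many common roots. The hypothesis gives $b_1=b_2=0$. So $a_1,a_2$ are
coprime, and a matrix in $\GL_2(R)$ takes the pair to $(t,0)$.

Now let $\delta\ne0$, and let $\Lambda\subset Rt\oplus Rs$ be the submodule
spanned by the pair. The four coefficients generate the unit ideal. By the
Smith normal form, $Rt\oplus Rs$ has a basis $v,e$ with
\[
 \Lambda=Rv\oplus R\delta e.
\]
Our pair is thus equivalent to $(v,\delta e)$. Write $v=\alpha t+\beta s$
and $e=pt+qs$, and scale $e$ so that $\alpha q-\beta p=1$.

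We may arrange that $\beta(0)=0$. If $\delta(0)=0$, this is automatic,
because the hypothesis then forces $b_1(0)=b_2(0)=0$. If $\delta(0)\ne0$,
replace $e$ by $e+v$ if necessary to make $q(0)\ne0$, and then add a
suitable scalar multiple of $\delta e$ to $v$. These operations preserve
$\Lambda$ and the determinant. If $\beta=0$, then $\alpha\in k^\times$ and
the pair is trivial. We therefore assume $\beta\ne0$. Since $x$ divides
$\beta$, we have $(\alpha,\beta x)=R$.

A common root of $b_1,b_2$ is a root of $\beta$, and a common root of
$a_1,a_2$ is a root of $\alpha$. The hypothesis thus gives a factorization
$\delta=\delta_1\delta_2$, where $\delta_1$ divides a power of $\beta$ and
$\delta_2$ divides $\alpha^{Nj}$ for some $j\geq1$. Put
\[
 \kappa=\frac{\alpha^{Nj+1}}{\delta_2},\qquad
 b=\delta_1\bigl(\beta^Nx^{N-2}\bigr)^j.
\]
The polynomials $b$ and $\beta$ have the same roots. In $Q(v)$ we have
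$de=0$ by Lemma~\ref{lem:dickson}(i), and $s=\alpha e$ because
$s=\alpha e-pv$ in $B$. Hence
\[
 \kappa\,\delta e=\delta_1\alpha^{Nj+1}e=b\alpha e=bs\quad\text{in }Q(v).
\]
Modulo $\alpha$, the element $v\equiv\beta s$ is primitive, and $bs$ is a
unit multiple of it. Proposition~\ref{prop:exchange} with $\pi=\alpha$
gives
\[
 (v,\delta e)\sim(bs,w),\qquad\kappa w=-v\quad\text{in }Q(bs).
\]
The element $bs$ is also primitive modulo $\alpha$. By
Lemma~\ref{lem:cancel}, $w=-\lambda v$ in $Q(bs)$ for some $\lambda\in R$.
Our pair is therefore equivalent to
\[
 (bs,\ \lambda\alpha t+\lambda\beta s).
\]
Every root of $b$ is a root of $\lambda\beta$. This generating pair is
trivial by Proposition~\ref{prop:triangular}, and Lemma~\ref{lem:graph}
completes the proof.
\end{proof}

\appendix
\section{Ground fields of positive characteristic}\label{appendix:fields}

\subsection{Characteristic prime to the degree}

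In Section~\ref{sec:criterion}, the characteristic was used only to invert
$Nl$ in the proof of Proposition~\ref{prop:triangular}. There $l$ may be any
sufficiently large integer. Choosing it prime to the characteristic, we
see that Theorem~\ref{thm:intro-criterion} holds over every algebraically
closed field in which $N\ne0$.

\subsection{The remaining characteristics}

When the characteristic divides $n+1$, the root in \eqref{eq:alpha} does not
exist. For this case we recover the result of Bhatwadekar and Roy \cite{BR}
from a single exchange, now keeping the component $t^n$ fixed.

\begin{proposition}\label{prop:finite-field}
For every prime $p$ and every $n\geq3$, the embedding $\gamma_n$ is
rectifiable over $\mathbb F_p$.
\end{proposition}

\begin{proof}
Take $k=\mathbb F_p$ and $x=t^n$. Up to order, the pair of $\gamma_n$ is
$(v,w)=(t+xt^2,\ xt)$. Since $v\equiv t\pmod{xB}$, the element $v$ is
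primitive modulo $x$. By Lemma~\ref{lem:cancel}, the module $Q(v)$ is
annihilated by a nonzero polynomial $1-\lambda x$. It is therefore a finite
set, on which $x$ acts bijectively. Choose $j\geq1$ such that $x^{j+1}$
acts as the identity. Then $t=x^jw$ in $Q(v)$.
Proposition~\ref{prop:exchange}, with $\pi=x$, $\kappa=x^j$ and $v'=t$,
shows that the pair is trivial, and Lemma~\ref{lem:graph} applies.
\end{proof}

Together with Theorem~\ref{thm:abhyankar}, this proves
Theorem~\ref{thm:intro-abhyankar}.

\end{document}
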